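# B-semiampleness in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the b-semiampleness conjecture in characteristic $p>d\cdot d!$ for log Calabi–Yau fibrations of relative dimension $d$ with log canonical geometric generic fiber. We do not assume resolution of singularities, semistable reduction or the minimal model program. The required sections are polynomial invariants of the trace of the relative Frobenius morphism. As applications, we obtain a canonical bundle formula and Baily–Borel compactifications for families of polarized Calabi–Yau varieties.

## 1. Introduction

The canonical bundle formula describes the log canonical divisor of a log Calabi–Yau fibration in terms of a discriminant and a moduli part on the base. Over $\mathbb C$, Kawamata and Ambro proved positivity theorems for the moduli part [Kaw98, Amb05]. The conjecture that it becomes semiample on a birational model of the base [PS09, Conjecture 7.13.1] was proved by Bakker, Filipazzi, Mauri and Tsimerman [BFMT25]; see also [HLS26]. These proofs rest on Hodge theory.

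In characteristic $p>0$, Patakfalvi, Schwede and Zhang studied the trace of the relative Frobenius morphism in families and deduced weak positivity theorems [PSZ18], cf. [Pat14]. For Calabi–Yau fibrations, the trace gives an effective divisor on the base when the generic fiber is globally $F$-split [DS17, Eji19]. Fibrations in curves can be treated with the moduli of curves [Wit21]. Benozzo proved that the moduli part is nef over a one-dimensional base, for threefolds with $p>5$ and conditionally in higher dimension [Ben23].

Two difficulties remain in general. Without semistable reduction, it is unclear that the moduli part is determined on any single model of the base. Moreover, the trace vanishes on the canonical form of a fiber that is not $F$-split. We overcome both once $p$ exceeds an explicit bound depending only on the dimension of the fibers.

Let $k$ be an algebraically closed field of characteristic $p$. Let $f:X\to V$ be a surjective morphism of normal projective $k$-varieties, of relative dimension $d\ge1$, and let $\Delta$ be a $\mathbb Q$-divisor on $X$. We assume:

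$(*)$ The geometric generic fiber $(X_{\bar\eta},\Delta_{\bar\eta})$ is normal, connected and log canonical, with $\Delta_{\bar\eta}\geq 0$ and $K_{X_{\bar\eta}}+\Delta_{\bar\eta}\sim_{\mathbb Q}0$.

Choose a relative $r$-canonical form $\theta$ whose divisor on the generic fiber is $-r\Delta$. For a prime divisor $P$ over $V$, with valuation ring $R$, put
$$\operatorname{mult}_P\mathbf M=\frac1r\,\inf_{R',\,Y}\ \frac{\operatorname{ord}_Y\theta}{e(R'/R)}. \tag{1.1}$$
Here $R'$ runs over the valuation rings above $R$ in finite extensions of $k(V)$, and $e(R'/R)$ is the ramification index. The divisor $Y$ runs over the components of the special fibers of smooth, possibly non-proper, $R'$-schemes birational to the base change of $X$.

We call $\mathbf M$ the *moduli part*. In characteristic zero, (1.1) gives the usual moduli b-divisor. In characteristic $p$, allowing base change keeps the contribution of wild fibers [BM77] out of $\mathbf M$.

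**Theorem A** (Theorem 6.1). *Assume $(*)$ and $p>d\cdot d!$. Then $\mathbf M$ is b-semiample. That is, there is a normal projective birational model $V'\to V$ on which the trace $M_{V'}$ is $\mathbb Q$-Cartier and semiample, and $M_{V'}$ pulls back to the trace of $\mathbf M$ on every higher model.*

The dimension of $V$, the index $r$ and the degree of the fibers are unrestricted. The condition on $p$ is vacuous for $d=1$. It reads $p\geq5$ for $d=2$ and $p\ge19$ for $d=3$.

**Theorem B** (Corollary 6.2). *Suppose in addition that $\Delta\ge0$ and $K_X+\Delta\sim_{\mathbb Q}f^*D$. Then $D\sim_{\mathbb Q}K_V+B_V+M_V$ with $B_V\geq0$.*

We also obtain an analogue of the compactification of Calabi–Yau moduli constructed over $\mathbb C$ in [BFMT25].

**Theorem C** (Theorem 6.3). *Let $p>d\cdot d!$. Let $X\to U$ be a smooth projective family of connected polarized $d$-folds over a normal variety, with $\omega_{X/U}$ the pullback of a line bundle $\lambda$. Assume that each numerically polarized variety occurs only finitely often as a fiber. Then $U$ is an open subset of a normal projective variety $U^{\mathrm{BB}}$ on which $\lambda$ extends to an ample $\mathbb Q$-line bundle. This extension represents $\mathbf M$.*

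The following result replaces semistable reduction. Its terms are defined in Section 2.

**Theorem D** (Theorem 4.4). *Let $K$ be an algebraically closed valued field, of any rank, of characteristic $p>d\cdot d!$. Let $\theta$ be a log canonical pluricanonical form on a $d$-dimensional $K$-variety. Then the order of $\theta$ attains a minimum among the components of the special fibers of smooth models.*

To prove Theorem D, we show by a degree count that the relevant valuations are unramified over a rational function field. There we compare Frobenius traces using key polynomials. The argument also yields an identity $1=P(h_1,\dots,h_m)$ among functions attached to Frobenius splittings of the function field.

For Theorem A, we regard the trace as a tensor $E^{\otimes p}\to E^{(p)}$ on a finite-dimensional space of forms. The identity makes the reduction of this tensor semistable. Its invariants therefore generate a multiple of $\mathbf M$ at every valuation of the base.

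Several ideas come from earlier work. The order function on components is that of [MN15, Tem16]. Log discrepancies of general valuations are defined through Frobenius in [Can17]. Lemma 3.1 adapts the weight count behind Mumford's multiplicity bound for semistable varieties [Mum77]. Proposition 3.2 is a higher-dimensional relative of henselian rationality [Kuh19].

The hypothesis on $p$ is used only in Proposition 3.2. We do not know whether it is necessary.

**Question.** Do Theorems A and D hold for $p\le d\cdot d!$?

### 1.1. Organization

Section 2 fixes notation for forms and valuations. Section 3 contains the degree count, and Section 4 proves Theorem D. The invariants are constructed in Section 5 and applied in Section 6. The Appendix states the results from valuation theory that we use.

## 2. Notation and setup

### 2.1. Forms and the trace

A superscript $(p)$ denotes base change by the Frobenius of the base. For a smooth morphism $U\to S$ of relative dimension $d$, we have the trace of the relative Frobenius
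$$C:F_*\omega_{U/S}\to\omega_{U/S}^{(p)}.$$
It commutes with étale maps and arbitrary base change [PSZ18, Section 2]. Write $d\log x=\bigwedge_i dx_i/x_i$. In étale coordinates, $C$ sends $x^a\,d\log x$ to $(x^{a/p}\,d\log x)^{(p)}$ if $p\mid a$, and to zero otherwise.

Let $L$ be the function field of a geometrically integral $d$-dimensional variety over a field $K$ of characteristic $p$. For $j\in\mathbb Z$ put
$$\Omega_j=(\wedge^d\Omega_{L/K})^{\otimes(p-1)j}.$$
Twisting the trace gives $K$-linear maps $C:\Omega_{pj-1}\to\Omega_j^{(p)}$. If $K$ is perfect, we identify $\Omega_j^{(p)}$ with $\Omega_j$. Then $C$ is additive and $C(a^pb)=aC(b)$.

We fix $0\ne\theta\in\Omega_\ell$ with $\ell\ge1$, and set $r=(p-1)\ell$. Every pluricanonical form has a power of this kind. Until the end of Section 4, the field $K$ is algebraically closed.

**Definition 2.1.** The form $\theta$ is *log canonical* if it has a pole of order at most $r$ along every prime divisor of every normal model of $L/K$. A *splitting form* is a nonzero $\eta\in\Omega_1$ with $C(\eta^{-1})=1$.

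Log canonicity persists over algebraically closed extensions of $K$, since a divisor violating it can be spread out and specialized. Every nonzero form $(d\log x)^{p-1}$ is a splitting form.

Choose a nonzero $d$-form $\omega$, and write
$$\theta=g\omega^r,\qquad \varphi(f)=C(f\omega)/\omega .$$
The splitting forms are exactly the forms $\eta_f=\omega^{p-1}\varphi(f)^p/f$ with $\varphi(f)\neq0$. For any valuation $u$,
$$u(\theta/\eta_f^\ell)=u(g)+\ell\,\delta_u(f),\qquad\text{where }\ \delta_u(f)=u(f)-p\,u(\varphi(f)). \tag{2.1}$$
Multiplying $f$ by a $p$-th power does not change $\delta_u(f)$.

### 2.2. Components

Let $v$ be a valuation of $K$, possibly trivial. Denote its ring by $O$, its maximal ideal by $\mathfrak m$, its residue field by $\kappa$ and its value group by $\Gamma$. Valuations of $L$ extend $v$ unless we say otherwise.

A valued field is *maximal* if it has no proper immediate extension. Maximal immediate extensions of $K$ exist and are algebraically closed. We call $u$ *unramified* over its restriction $u_0$ to a subfield of finite index if $O_u$ is a localization of an étale $O_{u_0}$-algebra.

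**Definition 2.2.** A *component* of $L$ is a valuation $w$ whose residue field has transcendence degree $d$ over $\kappa$.

By (A1), components are exactly the valuations given by generic points of special fibers of smooth $O$-models of $L$. They have value group $\Gamma$. The free module $\wedge^d\Omega_{O_w/O}$ extends $w$ to all pluricanonical forms. We have
$$w(d\log x)\ge0,\qquad w(C\alpha)\ge w(\alpha)/p,\qquad w(\eta)\ge0 \tag{2.2}$$
for all $x\in (L^\times)^d$, all $\alpha\in\Omega_{pj-1}$ and all splitting forms $\eta$. The first inequality holds because each $x_i$ is a constant times a unit. It is an equality for an adapted basis as in (A1). The second holds because the trace is defined on a smooth model. The third follows from the second with $\alpha=\eta^{-1}$.

Fix a model $X$ of $L$ and $c\in K^\times$. A component with $w(\theta)=v(c)$ exists if and only if the following holds:

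$(\dagger)$ There is a smooth, finitely presented, surjective $U\to\operatorname{Spec}O$, with generic fiber open in $X$, on which $\theta/c$ generates $\omega_{U/O}^{\otimes r}$.

**Lemma 2.3.** *Let $K\subseteq K'$ be an extension of algebraically closed valued fields, and let $c\in K^\times$. If $L$ has a component with $w(\theta)=v(c)$, then so does $LK'=\operatorname{Frac}(L\otimes_KK')$. The converse holds if $v$ is nontrivial on $K$.*

*Proof.* Condition $(\dagger)$ is stable under base change. Conversely, data as in $(\dagger)$ over $O'$ descend to a finitely generated $O$-subalgebra $R\subseteq O'$. The open immersion is defined over $(R\otimes_OK)[1/a]$ for some $0\neq a\in R$. By (A3) there is an $O$-homomorphism $R\to O$ that is nonzero on $a$. Pull back along it. ∎

**Lemma 2.4.** *Let $u$ be unramified over its restriction $u_0$ to $L_0\subseteq L$, and let $g\in O_u^\times$. There is a finite set $S\subset O_{u_0}$ such that every valuation ring of $L_0$ containing $S$ has an unramified extension to $L$ at which $g$ is a unit. This includes valuation rings that do not extend $O$.*

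*Proof.* By the local structure of étale algebras, $O_u$ is a localization of $O_{u_0}[\alpha]$, where $\alpha$ has minimal polynomial $P\in O_{u_0}[T]$ and $P'(\alpha)$ is a unit. Write $g=G_1(\alpha)/G_2(\alpha)$, where $G_i\in O_{u_0}[T]$ and the $G_i(\alpha)$ are units.

Put $b=(P'G_1G_2)(\alpha)$. Since $u(b)=0$, some non-leading coefficient $c$ of the characteristic polynomial of $b$ is a unit. Let $S$ consist of $c^{-1}$ and the coefficients of $P,G_1,G_2$.

If $O_0\supseteq S$ is a valuation ring of $L_0$, then $b$ is not nilpotent in the closed fiber of $O_0[\alpha]$. Localize at a point of that fiber where $b$ is invertible. ∎

## 3. Valuations in large characteristic

**Lemma 3.1.** *Let $Y\subseteq\mathbb P^M_\kappa$ be a closed subscheme of degree $D$ whose irreducible components all have dimension $d$. Let $Z\subseteq Y$ be an irreducible subvariety spanning $\mathbb P^M$, and let $\mu$ be the multiplicity of $Y$ at the generic point of $Z$. Then $\mu M\le dD$.*

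*Proof.* Choose coordinates so that all coordinate points lie on $Z$. Take flat limits $Y^*\supseteq Z^*$ under a diagonal one-parameter subgroup for which both limit ideals are monomial. The cycle of $Y^*$ is a sum $\sum m_\sigma\mathbb P_\sigma$ of coordinate $d$-planes, with $\sum m_\sigma=D$. By upper semicontinuity, $Y^*$ has multiplicity at least $\mu$ at every point of $Z^*$.

The set $Z^*$ is a connected union of coordinate subspaces and contains all $M+1$ coordinate points. Its coordinate lines therefore contain a spanning tree, which has $M$ edges. At a general point of an edge $e$ we get $\sum_{\sigma\supseteq e}m_\sigma\geq\mu$. Each $\sigma$ has $d+1$ vertices, so it contains at most $d$ edges of the tree. Summing over the edges gives the inequality. ∎

**Proposition 3.2.** *Let $K$ be maximal and $p>d\cdot d!$. Let $u$ be a valuation of $L$ with value group $\Gamma$. There is a transcendence basis $z_1,\dots,z_{d'},x_1,\dots,x_e$ of $L/K$ such that:*

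(a) *the residues of the $z_i$ form a transcendence basis of the residue field of $u$ over $\kappa$;*

(b) *$u$ is unramified over $L_0=K(z,x)$.*

*Proof.* Take a projective model $X$ of $L$ and a high Veronese re-embedding $X\subseteq\mathbb P^M$ into its linear span. Let $D$ be its degree. The ratio $D/M$ tends to $d!$, so we may assume $dD/M<p$. We may also assume that lifts of a transcendence basis of the residue field of $u$ are ratios of linear forms.

View the linear forms as a subspace of $L$. By (A2) it has a basis $s_0,\dots,s_M$ of units whose residues are linearly independent over $\kappa$. Let $\mathcal X$ be the closure of $X$ in $\mathbb P^M_O$ in these coordinates. It is flat, and its special fiber $Y$ is equidimensional of dimension $d$ and has degree $D$.

The center $\xi$ of $u$ is the point $[\bar s_0:\dots:\bar s_M]$. Its closure spans $\mathbb P^M_\kappa$, and its dimension $d'$ is the residual transcendence degree of $u$. By Lemma 3.1, the ring $\mathcal O_{Y,\xi}$ has multiplicity $\mu<p$.

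Choose $z_i\in\mathcal O_{\mathcal X,\xi}$ lifting a separating transcendence basis of $\kappa(\xi)/\kappa$. Choose $x_j\in\mathcal O_{\mathcal X,\xi}$ lifting a system of parameters that generates a reduction of the maximal ideal of $\mathcal O_{Y,\xi}$. The map $(z,x)$ to $\mathbb A^d_O$ is quasi-finite at $\xi$, with separable residue extension. It therefore induces a finite map $A\to B$ of strictly henselized local rings with the same residue field.

We claim that $B$ has generic rank $\mu$ over the domain $A$. The ring $A/\mathfrak mA$ is regular local, with regular parameters $x$. So the rank of $B/\mathfrak mB$ over it is the multiplicity of $(x)$ in $B/\mathfrak mB$, which is $\mu$. The ring $A_{\mathfrak mA}$ is a valuation ring with value group $\Gamma$. Since $B$ is $O$-flat, the finite module $B\otimes_AA_{\mathfrak mA}$ is torsion-free, hence free. This proves the claim. In particular, $(z,x)$ is a transcendence basis.

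Let $L_0^{\mathrm{sh}}$ be the strict henselization of $(L_0,u)$, taken inside that of $(L,u)$. The compositum $LL_0^{\mathrm{sh}}$ is a quotient of $B\otimes_AL_0^{\mathrm{sh}}$, so it has degree less than $p$ over $L_0^{\mathrm{sh}}$. The field $L_0^{\mathrm{sh}}$ is henselian, with divisible value group and separably closed residue field. By Ostrowski's lemma its finite extensions have $p$-power degree. Hence $L\subseteq L_0^{\mathrm{sh}}$, and (b) follows from (A5). ∎

## 4. Minimizing components

Throughout this section $p>d\cdot d!$.

Let $u$ and $u_1$ be valuations with values in one ordered group, defined on $L$ or on constant extensions of $L$. We write $u_1\preceq u$ if for every splitting form $\eta_1$ on the field of $u_1$ there is a splitting form $\eta$ on the field of $u$ with
$$u_1(\theta/\eta_1^\ell)\le u(\theta/\eta^\ell).$$
This relation is transitive. If $w\preceq u$ and $w$ is a component, then taking $\eta_1=(d\log x)^{p-1}$ for an adapted basis $x$ gives
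$$w(\theta)\le u(\theta/\eta^\ell)\quad\text{for some }\eta. \tag{4.1}$$
We verify the relation using (2.1) and the next lemma.

**Lemma 4.1.** *Suppose that $\varphi(f)\neq0$ and $f=\sum b_i^pf_i$, where for all $i$*
$$u_1(f)\le p\,u_1(b_i)+u(f_i),\qquad u_1(\varphi(f_i))=u(\varphi(f_i)).$$
*Then $\delta_{u_1}(f)\le\delta_u(f_i)$ for some $i$.*

*Proof.* We have $\varphi(f)=\sum b_i\varphi(f_i)$, so $u_1(\varphi(f))\ge u_1(b_i)+u(\varphi(f_i))$ for some $i$. Subtract $p$ times this from the first inequality. ∎

**Proposition 4.2.** *Let $K$ be maximal and let $u$ have value group $\Gamma$. Then there is a component $w\preceq u$.*

*Proof.* Suppose that $u$ is not a component. By induction it suffices to find $u'\preceq u$ with value group $\Gamma$ and larger residual transcendence degree.

Take $L_0=K(z,x)$ as in Proposition 3.2, so that $e\ge1$, and let $u_0=u|_{L_0}$. Use $\omega=dz\wedge dx$ in (2.1). Write $g=cg_1$ with $c\in K^\times$ and $u(g_1)=0$. Let $S$ be the set given by Lemma 2.4 for $g_1$.

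Write $L_0=F(y)$, where $y=x_e$ and $F$ is generated over $K$ by the other coordinates. Apply (A4) to the product of the numerators and denominators of the nonzero elements of $S$. We get a monic $Q\in F[y]$ whose truncation $u_Q$ is a valuation agreeing with $u_0$ on this product. Since $u_Q\le u_0$ on $F[y]$, they agree on each factor. So the ring of $u_Q$ contains $S$.

The valuation $u_Q$ agrees with $u_0$ on $F$ and has value group $\Gamma$. If $a\in K$ and $v(a)=u_0(Q)$, the residue of $Q/a$ at $u_Q$ is transcendental over the residue field of $F$. As $F$ contains all the $z_i$, the residual transcendence degree has increased. Let $u'$ be an unramified extension of $u_Q$ to $L$ at which $g_1$ is a unit. Then $u'(g)=u(g)$.

It remains to bound each $\delta_{u'}(f)$ by a value of $\delta_u$. We do this in two steps.

First, $O_{u'}$ is generated over the ring of $u_Q$ by $p$-th powers, because it is a localization of an étale algebra. Lemma 4.1 therefore bounds $\delta_{u'}(f)$ by $\delta_{u_Q}(h)$ for some $h\in F(y)$. After multiplying by a $p$-th power, we may assume $h\in F[y]$.

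Next, expand $h=\sum h_iQ^{pi}$ with $\deg h_i<p\deg Q$. By the definition of $u_Q$,
$$u_Q(h)\le p\,u_Q(Q^i)+u_Q(h_i)\le p\,u_Q(Q^i)+u_0(h_i).$$
The map $\varphi$ sends $Fy^{pj+p-1}$ into $Fy^j$, and it kills $Fy^n$ if $p\nmid n+1$. Hence $\deg\varphi(h_i)<\deg Q$, and so $u_Q(\varphi(h_i))=u_0(\varphi(h_i))$. Lemma 4.1 gives $\delta_{u_Q}(h)\le\delta_u(h_i)$ for some $i$. ∎

**Proposition 4.3.** *Let $K$ be maximal and $\theta$ log canonical. For every valuation $u$ of $L$ there are a component $w$ and a splitting form $\eta$ with $w(\theta)\le u(\theta/\eta^\ell)$.*

*Proof.* We may assume that $u$ is nontrivial.

*Step 1: enlarging the constants.* Let $\Gamma'=u(L^\times)\otimes\mathbb Q$, and write $\Gamma'=\Gamma\oplus\Lambda$. The $\mathbb Q$-vector space $\Lambda$ is finite-dimensional by Abhyankar's inequality. Adjoin variables to $K$ whose values form a basis of $\Lambda$, and let $K_1$ be a valued algebraic closure of the resulting field. Let $K'$ be a maximal immediate extension of $K_1$.

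Using bases $(f_i)$ as in (A2), define on $L\otimes_KK'$
$$u'\Big(\sum f_i\otimes c_i\Big)=\min_i\big(u(f_i)+v(c_i)\big).$$
This is the tensor product filtration. Its graded ring is
$$\operatorname{gr}L\otimes_{\operatorname{gr}K}\operatorname{gr}K'\cong(\operatorname{gr}L)[\Lambda],$$
which is a domain. So $u'$ defines a valuation of $LK'$ with value group $\Gamma'$. Lemma 4.1, with $b_i=c_i^{1/p}$, shows that $u'\preceq u$.

By Proposition 4.2 and (4.1), there are a component $w'$ of $LK'$ and a splitting form $\eta$ on $L$ with $w'(\theta)\le u(\theta/\eta^\ell)$.

*Step 2: returning to $L$.* By Lemma 2.3, the field $LK_1$ has a component $w_1$ with $w_1(\theta)=w'(\theta)$. It is Abhyankar over $K$, and hence so is its restriction $u^*$ to $L$.

Take an adapted basis $x$ for $u^*$ as in (A1), and write
$$\theta=c\,x^a g_1\,(d\log x)^r,\qquad c\in K^\times,\quad a\in\mathbb Z^d,\quad u^*(g_1)=0.$$
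Put $b^*=(u^*(x_i))_i$. By (2.2),
$$v(c)+a\cdot b^*\le w_1(\theta)\le u(\theta/\eta^\ell). \tag{4.2}$$

*Step 3: linear programming.* For a weight vector $b$, let $w_b$ be the monomial valuation of $K(x)$ that extends $v$ and has $w_b(x_i)=b_i$. Then $u^*$ is unramified over $w_{b^*}$. Let $S\subset K(x)$ be the set given by Lemma 2.4 for $g_1$.

Write each element of $S$ as a quotient of polynomials, and choose a term of the denominator of least value at $b^*$. Require that every term of the numerator have value at least that of the chosen term. This is a finite system $\Pi$ of non-strict linear inequalities in $b$, with integer coefficients and constants in $\Gamma$. It is satisfied by $b^*$. For every solution $b$, the ring of $w_b$ contains $S$.

Fourier–Motzkin elimination is valid uniformly in all divisible ordered groups containing $\Gamma$. It gives two alternatives.

1. The function $v(c)+a\cdot b$ attains its minimum over the solutions of $\Pi$ in $(\Gamma')^d$ at some $b\in\Gamma^d$.
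2. The homogeneous system associated with $\Pi$ has a primitive solution $b\in\mathbb Z^d$ with $a\cdot b<0$.

In case 2, consider the toric divisorial valuation of $K(x)$ that is trivial on $K$ and has weights $b$. Its ring contains $S$. So it has an unramified extension to $L$ at which $g_1$ is a unit. Along this divisor $d\log x$ has a simple pole, and $\theta$ has a pole of order $r-a\cdot b>r$. This contradicts log canonicity.

In case 1, let $w$ be an unramified extension of $w_b$ at which $g_1$ is a unit. It is a component with $w(d\log x)=0$. Hence $w(\theta)=v(c)+a\cdot b$, and (4.2) completes the proof. ∎

**Theorem 4.4.** *Let $\theta$ be log canonical.*

(a) *The function $w\mapsto w(\theta)$ attains a minimum on the components of $L$. This minimum is unchanged on passing to a maximal immediate extension of $K$.*

(b) *Suppose that $K$ is maximal and the minimum is $0$. Then there are splitting forms $\eta_1,\dots,\eta_m$ and a polynomial $P\in O[T_1,\dots,T_m]$ without constant term such that*
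$$1=P(\eta_1^\ell/\theta,\dots,\eta_m^\ell/\theta). \tag{4.3}$$

*Proof.* Trivially valued fields are maximal. So by Lemma 2.3 we may assume throughout that $K$ is maximal.

The space of valuations of $L$ extending $v$ is quasi-compact. By Proposition 4.3 it is covered by the open sets
$$\{u: u(\theta/\eta^\ell)\ge w(\theta)\}.$$
Take a finite subcover, and let $w$ have the least value of $w(\theta)$ among the components occurring in it. Scale $\theta$ by a constant so that $w(\theta)=0$. Then every $u$ admits a splitting form $\eta$ with $u(\theta/\eta^\ell)\ge0$. If $u$ is a component, (2.2) gives $u(\theta)\ge0$. This proves (a).

Let $R\subseteq L$ be the $O$-algebra generated by all the functions $\eta^\ell/\theta$. Suppose that these functions and $\mathfrak m$ generate a proper ideal of $R$. Chevalley's theorem then gives a valuation extending $v$ that is positive on every $\eta^\ell/\theta$, which we have just excluded. So $1$ is a polynomial over $O$ in these functions, with constant term in $\mathfrak m$. Moving the constant term to the left and dividing by a unit gives (4.3). ∎

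## 5. Invariants of the trace map

**Notation 5.1.** Let $K_0\supseteq k$ be a field. Let $X$ be a projective, geometrically integral and geometrically normal $K_0$-variety of dimension $d$. Let $0\neq\theta\in\Omega_\ell$ have no zeros on the smooth locus $X^{\mathrm{sm}}$.

For an effective Weil divisor $H$ and $0\le j<\ell$, put
$$E_j=H^0\big(X^{\mathrm{sm}},\omega^{\otimes(p-1)j}(H)\big),\qquad E=\bigoplus_{j=0}^{\ell-1}E_j .$$
These spaces are finite-dimensional. Define a $K_0$-linear map $\Phi_\theta:E^{\otimes p}\to E^{(p)}$ by
$$\Phi_\theta(a_1\otimes\dots\otimes a_p)=\begin{cases}C(a_1\cdots a_p)&\text{on }E_j^{\otimes(p-1)}\otimes E_{j-1},\ \ 1\le j<\ell,\\ C(a_1\cdots a_p\,\theta^{-1})&\text{on }E_0^{\otimes(p-1)}\otimes E_{\ell-1},\end{cases}$$
and by zero on the other summands. Since $\theta^{-1}$ is regular, the argument of $C$ has poles bounded by $pH$. So the value lies in $E_j^{(p)}$ in the first case and in $E_0^{(p)}$ in the second.

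Put $N=\dim E$. Let $I$ be a $\mathrm{GL}_N$-invariant homogeneous polynomial over $k$ on $\operatorname{Hom}((k^N)^{\otimes p},(k^N)^{(p)})$, of degree $n\ell>0$. Then $I(\Phi_\theta)\in K_0$ does not depend on a basis of $E$. We call these elements, for all choices of $H$ and $I$, the *invariants of weight $n$*.

**Lemma 5.2.** *For $c\neq0$ in any extension of $K_0$, we have $I(\Phi_{c\theta})=c^{-n}I(\Phi_\theta)$.*

*Proof.* Choose $z$ with $z^\ell=c$, and let $\gamma$ act on $E_j$ by $z^j$. Then $\gamma$ multiplies the maps in the first line of the definition by $z$, and the map in the second line by $z^{1-\ell}$. So $\gamma\cdot\Phi_\theta=z\,\Phi_{c\theta}$. Apply $I$. ∎

**Lemma 5.3.** *Let $\Phi:E^{\otimes p}\to E^{(p)}$ be a linear map of finite-dimensional spaces over an algebraically closed field. Suppose that $W^{(p)}\subseteq\Phi(W^{\otimes p})$ for some nonzero subspace $W\subseteq E$. Then some homogeneous invariant of positive degree is nonzero at $\Phi$.*

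*Proof.* Otherwise the Hilbert–Mumford criterion [MFK94] gives a one-parameter subgroup that sends $\Phi$ to $0$ in the limit. It scales the part of $\Phi$ with input weights $a_1,\dots,a_p$ and output weight $b$ by $t^{pb-\sum a_i}$. So this part vanishes unless $pb>\sum a_i$.

Let $a$ be the largest integer with $W\subseteq E_{\ge a}$. Then $\Phi(W^{\otimes p})\subseteq(E_{>a})^{(p)}$. Hence $W\subseteq E_{>a}$, a contradiction. ∎

**Theorem 5.4.** *In Notation 5.1, assume that $p>d\cdot d!$ and that $\theta$ is log canonical over $\overline{K_0}$. Let $K\supseteq K_0$ be algebraically closed, with a valuation $v$ that is trivial on $k$. Put $a(v)=\min_w w(\theta)$. Then every invariant $\sigma$ of weight $n$ satisfies*
$$v(\sigma)+n\,a(v)\ge0,$$
*and equality holds for some invariant.*

*Proof.* By Theorem 4.4(a) we may assume that $K$ is maximal. By Lemma 5.2 we may scale $\theta$ by an element of $K^\times$, and so assume that $a(v)=0$. Fix a component $w$ with $w(\theta)=0$.

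By (A2), the elements of $E_j\otimes K$ with $w\ge0$ form a free $O$-lattice $\mathcal E_j$. Put $\mathcal E=\bigoplus\mathcal E_j$. By (2.2), $\Phi_\theta$ maps $\mathcal E^{\otimes p}$ into $\mathcal E^{(p)}$. Hence every invariant lies in $O$, which is the inequality.

For equality, take $\eta_i$ and $P$ as in (4.3). For $j\in\mathbb Z$, let $W_j\subset\Omega_j$ be the $O$-span of the finitely many monomials
$$\eta^\alpha\theta^b,\qquad \alpha\in\mathbb N^m,\quad |\alpha|\le\ell\deg P,\quad b\in\mathbb Z,\quad |\alpha|+\ell b=j.$$
All of them have $w\ge0$. Also $1\in W_0$ and $W_{j+\ell}=\theta W_j$.

Multiplying (4.3) by $\theta^b$ shows that $W_j$ is spanned by the monomials with $\alpha\neq0$. Let $\beta$ be such a monomial, with $\alpha_i>0$. Then $\beta/\eta_i\in W_{j-1}$, and
$$C\big(\beta^{p-1}\cdot\beta/\eta_i\big)=\beta\,C(\eta_i^{-1})=\beta .$$
Therefore
$$W_j\subseteq C(W_j^{p-1}W_{j-1}). \tag{5.1}$$

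This inclusion persists if all the $W_j$ are multiplied by one function $g$. Choose $g$ to be a common denominator, so that for $0\leq j<\ell$ the elements of $gW_j$ are $K$-linear combinations of forms defined over $K_0$. Scale $g$ so that $w(g)=0$. For sufficiently large $H$ we then have $gW_j\subseteq\mathcal E_j$.

Let $W$ be the image of $\bigoplus_{j=0}^{\ell-1}gW_j$ in $\mathcal E/\mathfrak m\mathcal E$. It is nonzero, since it contains the image of $g$. By (5.1) it satisfies the hypothesis of Lemma 5.3 for the reduction of $\Phi_\theta$.

Invariant polynomials over $\kappa$ are spanned by those over $k$. Taking a power to make the degree divisible by $\ell$, we obtain an invariant that is a unit of $O$. ∎

## 6. Global applications

### 6.1. The moduli part

**Theorem 6.1.** *Assume $(*)$ and $p>d\cdot d!$. Then $\mathbf M$ is b-semiample.*

*Proof.* Replacing $\theta$ by a power, we may apply Section 5 to the generic fiber over $K_0=k(V)$. Let $K=\overline{K_0}$. Suppose that $v$ extends $\operatorname{ord}_P$ to $K$. A smooth model over the ring of $v$ descends to a finite extension of $K_0$, so
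$$\operatorname{mult}_P\mathbf M=a(v)/r.$$

Now let $v$ be any valuation of $K$ that is trivial on $k$, with ring $O$. Choose $c\in K^\times$ with $v(c)=a(v)$. By Theorem 5.4 there is an invariant $\sigma$, of some weight $n$, with $\sigma c^n\in O^\times$.

Choose a model as in $(\dagger)$ for $\theta/c$. It descends to a smooth surjective scheme over a finitely generated $k$-subalgebra $R\subseteq O$, on which $\theta/c$ is still a generator. Enlarge $R$ so that $\sigma c^n\in R^\times$.

Let $v'$ be a valuation of $K$ whose ring contains $R$. Base change of the model gives $a(v')\le v'(c)$. Theorem 5.4 gives
$$n\,a(v')\ge-v'(\sigma)=n\,v'(c).$$
So $\sigma$ attains equality in Theorem 5.4 on an open neighborhood of $v$.

The Riemann–Zariski space of $K/k$ is quasi-compact. Hence finitely many invariants $\sigma_0,\dots,\sigma_s\in K_0^\times$ suffice, and after taking powers they have the same weight $n$. Thus
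$$nr\operatorname{mult}_P\mathbf M=-\min_i\operatorname{ord}_P(\sigma_i)$$
for every prime divisor $P$ over $V$.

Let $V'$ be the normalized graph of $[\sigma_0:\dots:\sigma_s]:V\dashrightarrow\mathbb P^s$. The formula says that $nrM_{V'}$ is Cartier and generated by the $\sigma_i$, and that it pulls back to the trace of $nr\mathbf M$ on every higher model. ∎

**Corollary 6.2.** *If moreover $\Delta\ge0$ and $K_X+\Delta\sim_{\mathbb Q}f^*D$, then $D\sim_{\mathbb Q}K_V+B_V+M_V$ with $B_V\ge0$.*

*Proof.* Changing $\theta$ changes $\mathbf M$ by a $\mathbb Q$-principal b-divisor. So we may take $r$ sufficiently divisible and assume that, over the smooth locus of $V$,
$$\operatorname{div}(\theta)+r\Delta=f^*\,r(D-K_V).$$
Let $P\subset V$ be a prime divisor, with ring $R$ and uniformizer $\pi$. Let $n$ be its coefficient in $r(D-K_V)$, and let $G\subset X$ be a prime divisor dominating $P$. At the generic point of $G$ we have $\theta/\pi^n=\omega_0^r/g$, where $\omega_0$ generates $\omega_{X/R}$ and $g$ is regular.

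Extend $\operatorname{ord}_G$ to a valuation $w$ of $\overline{K_0}(X)$, normalized by $w(\pi)=1$. It is a component. For a suitable $R'$ as in (1.1), it is given by a smooth point of the normalization $\nu$ of $X_{R'}$.

Finite duality embeds $\nu_*\omega$ into $\omega_{X_{R'}/R'}$, so $w(\omega_0)\le0$. Hence $w(\theta)\le n$. Thus $B_V=D-K_V-M_V$ is effective. ∎

### 6.2. Baily–Borel compactifications

**Theorem 6.3.** *In the situation of Theorem C, let $V'$ be as in Theorem 6.1 for a projective birational model of the family. Put*
$$\mathcal R=\bigoplus_{n\geq 0}H^0(V',\lfloor nM_{V'}\rfloor),\qquad U^{\mathrm{BB}}=\operatorname{Proj}\mathcal R.$$
*Then $U\dashrightarrow U^{\mathrm{BB}}$ is an open immersion, and the natural ample $\mathbb Q$-line bundle restricts to $\lambda$.*

*Proof.* By Theorem 6.1, $U^{\mathrm{BB}}$ is normal and projective, and its function field is algebraically closed in $k(U)$.

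Consider a valuation centered on $U$ and a local generator $\omega$ of $\lambda$. The special fiber of the family is a component at which $\omega$ has order $0$. Every component is centered on this smooth proper model, so $\omega$ has nonnegative order at it. Hence $\mathbf M$ is the pullback of $\lambda$ over $U$, and $U\to U^{\mathrm{BB}}$ is a morphism. By Zariski's main theorem it suffices to show that this morphism is quasi-finite.

Let $s,s'\in U(k)$ have the same image, and let $A$ be the polarization. For $n\gg0$, the sheaf $E=f_*A^n$ is locally free and commutes with base change. It embeds $X_s$ and $X_{s'}$ as projectively normal varieties cut out by quadrics.

For $q=p^e$, the iterated trace defines, locally on $U$,
$$\Phi:E^{\otimes q}\to E^{(q)},\qquad g_1\otimes\dots\otimes g_q\mapsto\varphi^e(g_1\cdots g_q),$$
where $\varphi^e(g)=C^e(g\omega)/\omega^{(q)}$. Replacing $\omega$ by $c\omega$ multiplies $\Phi$ by $c^{1-q}$. So an invariant polynomial of degree $m$ gives a section of $\lambda^{(q-1)m}$. The lattice argument in Theorem 5.4 applies unchanged and shows that these sections belong to $\mathcal R$.

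We claim that for $n\gg 0$, and then $e\gg0$, both fibers satisfy
$$\varphi^e\big(g\cdot H^0(A^{(q-a)n})\big)=H^0(A^n)\qquad\text{for } a\in\{1,2\},\ \ 0\ne g\in H^0(A^{an}). \tag{6.1}$$
Indeed, $\varphi:F_*\mathcal O\to\mathcal O$ is surjective on a smooth fiber. By Serre vanishing we may choose $n$ so that $H^0(A^{pm})\to H^0(A^m)$ is onto for all $m\ge n$.

The sections $g$ have bounded multiplicities. So for one $i$, all the maps $\varphi^i(g\,\cdot):F^i_*A^{-an}\to\mathcal O$ are surjective. Relative Serre vanishing over the projective space of the $g$ makes them surjective on sections after twisting by $A^{p^jn}$, for $j\gg0$. Composing with $\varphi^j$ gives (6.1).

By (6.1) with $a=1$, the tensors $\Phi_s$ and $\Phi_{s'}$ are stable for the special linear group. To see this, take a nontrivial one-parameter subgroup, and a weight vector $g$ whose weight exceeds the least weight $b$. Since $\Phi(g\otimes E^{\otimes(q-1)})=E^{(q)}$, some nonzero part of $\Phi$ has weight $qb-\sum a_i<0$.

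Scalars act trivially, so the invariants of the special and general linear groups coincide. As $s$ and $s'$ have the same image in $\operatorname{Proj}\mathcal R$, the two tensors have the same image in the projective GIT quotient. Being stable, they are conjugate up to a scalar [MFK94].

By (6.1) with $a=2$, the quadrics through a fiber are the tensors $Q\in E^{\otimes2}$ with $\Phi(Q\otimes E^{\otimes(q-2)})=0$. Hence $(X_s,A_s^n)\cong(X_{s'},A_{s'}^n)$. By assumption there are only finitely many such $s'$. ∎

## Appendix A. Results from valuation theory

Let $L/K$ be an extension of valued fields of finite transcendence degree. By Abhyankar's inequality, the rational rank of the quotient of value groups plus the residual transcendence degree is at most $\operatorname{trdeg}L/K$. The valuation is *Abhyankar* if equality holds. All three numbers are additive in towers, so this property passes to intermediate fields.

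**(A1)** [KK05, Section 3]. Let $K$ be algebraically closed, $L/K$ finitely generated, and $u$ Abhyankar. There is a transcendence basis $x_1,\dots,x_d$ such that the values of $x_1,\dots,x_\rho$ form a $\mathbb Z$-basis of $u(L^\times)/\Gamma$, and the other $x_i$ are units whose residues form a separating transcendence basis. We call such a basis *adapted*. The restriction of $u$ to $K(x)$ is monomial, and $u$ is unramified over it.

**(A2)** [HHM08, Proposition 12.1]. Let $K$ be maximal. Every finite-dimensional $K$-subspace of a valued extension field has a basis $(f_i)$ with $u(\sum c_if_i)=\min_i(v(c_i)+u(f_i))$ for all $c_i\in K$.

**(A3)** [Rob56]. An algebraically closed field with a nontrivial valuation is existentially closed in every valued extension field.

**(A4)** [NS18, Theorem 1.1 and Proposition 2.6]. Let $u$ be a valuation of $F(y)$ and let $0\neq h\in F[y]$. There is a monic nonconstant $Q\in F[y]$ such that the truncation
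$$u_Q\Big(\sum f_iQ^i\Big)=\min_i u(f_iQ^i),\qquad \deg f_i<\deg Q,$$
is a valuation and $u_Q(h)=u(h)$.

**(A5)** [KK05, Section 3]. A finite extension of a valued field lies in its strict henselization if and only if the extension of valuation rings is a localization of an étale extension.
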